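\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{stabthm}{Stabilization Theorem}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\sX}{\mathfrak{X}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ov}{\overline}
\newcommand{\ctop}{\chi_{\rm top}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}

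\begin{document}

\title{Logarithmic surfaces and stabilization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a morphism from the moduli stack of projective log smooth surfaces of general type with normal crossings to the stack of KSBA stable surfaces. It is the two-dimensional analogue of the stabilization of log curves. The surfaces need not be smoothable and the base need not be reduced. The construction is a minimal model program whose flips are defined by smoothing near one exceptional fiber at a time. It follows that the stable limit of a semistable degeneration of surfaces is determined by the central fiber, and that $d$-semistable surfaces of nonnegative Kodaira dimension satisfy the Bogomolov--Miyaoka--Yau inequality.
\end{abstract}

\maketitle

\section{Introduction} \label{section:intro}

We use the language of the minimal model program as in \cite{KM}; the other facts we need are recalled in \S\ref{section:definitions}. The two main theorems are proved in \S\ref{section:proofs}. All schemes are of finite type over $\CC$, and points are closed unless we say otherwise.

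Log geometry enlarges a moduli problem by admitting degenerate objects that are log smooth. Gillam \cite{G} characterizes, in terms of minimal objects, the problems of this kind that come from an ordinary stack with a log structure. His first example is F.~Kato's stack of log curves \cite{FK}. There the underlying objects are nodal curves, and contracting unstable components gives a morphism to $\ov{\mathcal M}_g$. In dimension two the counterparts of nodal curves are the $d$-semistable normal crossing surfaces \cite{Fr, KN, O}, and the counterpart of $\ov{\mathcal M}_g$ is the stack of stable surfaces of Koll\'ar, Shepherd-Barron and Alexeev \cite{KSB, Al, K2}. Our purpose is to construct the morphism between them.

The evident constructions fail. A $d$-semistable surface need not be smoothable \cite{PP}, so there may be no threefold on which to run the semistable minimal model program. If there are several smoothings, it is not clear that they have the same stable limit. On the surface itself, the ring $\bigoplus H^0(\omega^{m})$ is too large (\S\ref{section:aflip}), and for normal crossing surfaces it need not be finitely generated \cite{K1}. We will single out a subring of it. For this we need a class of surfaces that is closed under flips.

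\medskip
\noindent {\bf Definition.} A connected projective surface $X$ is \emph{prestable} iff each of its points is, \'etale locally, one of
\begin{enumerate}[label=P\theenumi., ref=P\theenumi]
\item \label{P1} a smooth point or a T-singularity, that is, a Du Val point or $(xy=w^{dr})/\mu_r$,
\item \label{P2} $(xy=0)/\mu_r$ with $r \geq 1$,
\item \label{P3} a triple point $(xyw=0)$,
\end{enumerate}
and $\tau(C) \geq 0$ for every double curve $C$. Here $\mu_r$ acts on $(x,y,w)$ with weights $(1,-1,a)$, where $a$ is prime to $r$. The number $\tau(C)$ is computed on the normalization of $C$: it is the sum of the degrees of the normal bundles in the two branches of $X$, plus the number of points lying over triple points. A \emph{prestable family} is a flat projective morphism $\pi : X \to S$ with prestable fibers such that every $\omega_{X/S}^{[m]}$ is flat over $S$ and commutes with base change.
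\medskip

A $d$-semistable surface has $\tau(C)=0$ for all $C$. Hence any flat projective family of connected $d$-semistable surfaces is a prestable family. In \S\ref{section:flips} we define the \emph{flip} $X \dashrightarrow X^+$ of a $K$-negative birational contraction of a prestable family. (The word covers steps that contract components.) It commutes with base change and comes with an inclusion of the pluricanonical algebra of $X^+$ in that of $X$.

\begin{thm} \label{thm:mmp}
Let $\pi : X \to S$ be a prestable family. Zariski locally on $S$ there is a finite sequence of flips $X = X_0 \dashrightarrow \cdots \dashrightarrow X_n$ such that either $K$ is nef on every fiber of $X_n$, or $X_n$ has a $K$-negative contraction onto a family of relative dimension at most one. The subalgebra
$$ R(X/S) := \bigoplus_{m \geq 0} \pi_* \omega_{X_n/S}^{[m]} \; \subseteq \; \bigoplus_{m \geq 0} \pi_* \omega_{X/S}^{[m]} $$
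is independent of the sequence, and so is defined over all of $S$. The \emph{Kodaira dimension} $\kappa(X_s) := \dim \Proj R(X_s) \in \{ -\infty, 0,1,2 \}$ is locally constant in $s$.
\end{thm}

We say that a prestable surface is of \emph{general type} iff $\kappa=2$. The main result, proved in \S\ref{section:stabilization}, is the

\begin{stabthm}
Let $X \to S$ be a prestable family with fibers of general type. Then $R(X/S)$ is finitely generated, its graded pieces are locally free and commute with every base change, and
$$ X^{\rm st} := \Proj_S R(X/S) \to S $$
is a family of KSBA stable surfaces. If $X_s$ is smooth, then $X^{\rm st}_s$ is its canonical model. If $K_{X/S}$ is relatively ample, then $X^{\rm st}=X$.
\end{stabthm}

The resulting morphism of moduli stacks is spelled out in \S\ref{section:logsurfaces}. Taking $S$ to be a curve gives:

\begin{cor}
Let $X$ be a $d$-semistable surface. In any flat projective family over a smooth curve with central fiber $X$ and smooth general fiber, the general fiber has Kodaira dimension $\kappa(X)$. If $\kappa(X)=2$, then its plurigenera are the numbers $\dim R(X)_m$, and the stable limit of the family is $X^{\rm st}$.
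\end{cor}

The theory also applies to surfaces with no smoothing. The log Chern numbers of a $d$-semistable surface are $c_1^2 = K_X^2$ and $c_2 = \ctop(X \setminus \operatorname{Sing} X)$. In \S\ref{section:chern} we prove:

\begin{thm} \label{thm:bmy}
A connected projective $d$-semistable surface with $\kappa \geq 0$ satisfies $c_1^2 \leq 3c_2$.
\end{thm}

Earlier results on minimal models in families start from a normal total space. Over a smooth base, the relative canonical model of a locally stable family of general type is a stable family; see \cite{Ka} and \cite[Ch.~4]{K2}. Meng and Zhuang \cite{MZ} extend this to a normal base, assuming the generic fiber is normal. For a single semi-log canonical variety the program cannot be run in general \cite{Fu}. Ambro and Koll\'ar \cite{AK} run it when the exceptional locus contains no log center lying on the conductor, and they point out that a threefold flip can extract a curve on the special fiber. Our flips do extract curves. The central fiber of a semistable extremal neighborhood, when it is normal, is studied explicitly and in families by Hacking, Tevelev and Urz\'ua \cite{HTU}.

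The observation behind our construction is that a prestable surface is unobstructed \emph{locally over the target of a $K$-negative contraction}. This is a relative form of arguments of Hacking \cite{Ha} and Hacking--Prokhorov \cite{HP}. Near each exceptional fiber, an arbitrary family is therefore pulled back from a generically smooth family over a smooth base, where the flip exists. We show that the result is independent of this choice and is again prestable.

We do not treat higher dimensions, where we have no substitute for this unobstructedness. Nor do we treat log smooth surfaces whose singularities are worse than normal crossings.

\section{Proofs} \label{section:proofs}

\subsection{Definitions} \label{section:definitions}

A \emph{$\QQ$-Gorenstein family} is a flat morphism, not necessarily proper, whose fibers are semi-log canonical (slc) surfaces and whose sheaves $\omega^{[m]}$ are flat and commute with base change. An slc surface $X$ has a \emph{canonical stack} $\sX \to X$, given locally by the index one cover. Its $\QQ$-Gorenstein deformations are the flat deformations of $\sX$ \cite[\S 3]{Ha}, \cite{AH}.

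Let $X$ be prestable. We write $D$ for the union of the double curves, $\nu : X^\nu \to X$ for the normalization, and $\ov{D} = \nu^{-1}(D)$. The stack $\sX$ has hypersurface singularities with invariant equations. Let $\T^i$ be the direct image on $X$ of $\mathcal{E}xt^i(\Omega_{\sX},\O_{\sX})$. The local equations show that $\T^1$ is the direct sum of a line bundle on $D$ and a sheaf supported at the T-singularities. The degree of this line bundle on a double curve $C$ is $\tau(C)$, by the triple point formula \cite{Fr} applied to $\sX$.

We use the following results.
\begin{itemize}
\item \emph{Vanishing} \cite[1.7]{Fu}. If $X$ is slc, $f : X \to Z$ is projective, and $L$ is a line bundle with $L+(m-1)K_X$ ample over $Z$, then $R^if_*(L \otimes \omega_X^{[m]})=0$ for $i>0$. The base point free, rationality and cone theorems also hold for $X$ \cite[1.15, 1.18, 1.19]{Fu}.
\item \emph{Abundance} \cite{AFKM}. On a projective slc surface, $K$ is semiample if it is nef.
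\item \emph{Base change.} Let $F : \X \to \Z$ be a projective morphism of $V$-schemes, $\F$ a coherent sheaf on $\X$ flat over $V$, and $z \in \Z$ a point over $v$. If the higher direct images of $\F|\X_v$ vanish at $z$, then those of $\F$ vanish near $z$. Where the higher direct images of $\F$ vanish, $F_*\F$ is flat over $V$ and $RF_*\F = F_*\F$ commutes with base change on $V$.
\end{itemize}
We often apply the last fact to all powers of a semiample line bundle. One neighborhood then works for all powers, because the higher direct images form finitely generated modules over the section ring.

For a variety $\Y$ over a smooth variety $V$ and a point $v \in V$, let $\Delta_v$ be the pullback to $\Y$ of $(t_1 \cdots t_N=0)$, where the $t_i$ are any local coordinates at $v$.

\begin{lem} \label{lem:total}
Let $\Y$ be a normal variety with $K_{\Y}$ $\QQ$-Cartier, dominating a smooth variety $V$. Suppose the general fiber is a surface with canonical singularities. Then $\Y \to V$ is a $\QQ$-Gorenstein family iff every pair $(\Y,\Delta_v)$ is log canonical near $\Y_v$. In this case $\Y$ is canonical, and a closed subset containing no lc center of $(\Y,\Delta_v)$ contains no component or slc center of $\Y_v$.
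\end{lem}

\begin{proof}
By adjunction and its inversion, the pairs are lc iff $\Y \to V$ is flat with slc fibers \cite[4.54, 4.55]{K2}. Assume this. An exceptional divisor over $\Y$ that dominates $V$ has discrepancy $\geq 0$ by the hypothesis on the general fiber. The center of any other lies in the Cartier divisor $\Delta_v$ for suitable coordinates, so its discrepancy is at least $-1+1$. Thus $\Y$ is canonical. The sheaves $\omega^{[m]}_{\Y/V}$ are then Cohen--Macaulay \cite[5.25]{KM}, hence flat over $V$ with $S_2$ restrictions to the fibers. They are invertible outside a finite subset of each fiber, so they commute with base change.

For the last statement, choose locally a function $h$ vanishing on the closed subset and on no lc center. Then $(\Y,\Delta_v+\epsilon \operatorname{div} h)$ is lc for small $\epsilon>0$, so $(\Y_v, \epsilon \operatorname{div} h)$ is slc by adjunction.
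\end{proof}

\subsection{An index theorem} \label{section:index}

\begin{lem} \label{lem:index}
Let $X$ be a prestable surface, and let $A,L,M$ be $\QQ$-Cartier divisors with $A$ ample. If $L^2>0$, $L \cdot M=0$ and $M^2 \geq 0$, then $A \cdot M=0$.
\end{lem}

\begin{proof}
We first show that $\xi \cdot A=0$ implies $\xi^2 \leq 0$. Let $Y_i$ be the components of $X^\nu$. Given rational numbers $a_i$, put $B_i = \sum (a_j-a_i)C$. The sum is over the components $C$ of $\ov{D} \cap Y_i$, and $Y_j$ is the component glued to $Y_i$ along $C$. The map $(a_i) \mapsto (A \cdot B_i)$ is the Laplacian of a connected graph with positive edge weights, so its image consists of the vectors with sum zero. We can therefore choose the $a_i$ so that $A \cdot (\xi|Y_i+B_i)=0$ for all $i$. The Hodge index theorem on the $Y_i$ gives
$$ 0 \geq \sum_i (\xi|Y_i+B_i)^2 = \xi^2 + 2 \sum_i \xi \cdot B_i + \sum_i B_i^2. $$
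The middle sum is zero, because each double curve occurs twice with opposite signs. The three nodes of $\ov{D}$ over a triple point with branches in $Y_i,Y_j,Y_k$ contribute
$$ 2 \sum_{\rm cyclic} (a_j-a_i)(a_k-a_i) = (a_i-a_j)^2+(a_j-a_k)^2+(a_k-a_i)^2 $$
to the last sum. That sum therefore equals $\sum_C (a_i-a_j)^2 \tau(C) \geq 0$, taken over the double curves. So $\xi^2 \leq 0$.

Now take $\xi = (A \cdot M)L-(A \cdot L)M$. We get $(A \cdot M)^2L^2+(A \cdot L)^2M^2 \leq 0$.
\end{proof}

\subsection{Contractions and smoothings} \label{section:smoothings}

\noindent {\bf Definitions.} A \emph{contraction} of a prestable family $X \to S$ is a morphism $f : X \to Z$ to a projective $S$-scheme with $f_*\O_X=\O_Z$ and $R^if_*\O_{X_s}=0$ for all $s$ and all $i>0$. Then $Z$ is flat over $S$, and every base change of $f$ is a contraction. We call $f$ \emph{birational} iff the $Z_s$ have dimension two, and \emph{of fiber type} iff they have smaller dimension. We call $f$ \emph{negative} iff $-K_{X/S}$ is $f$-ample. We call $f$ \emph{weakly negative at} $s$ iff $-K_{X_s}$ is big on each component and each double curve of $X_s$ that $f$ maps to a point.
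\medskip

If $f$ is birational, then $Z_s$ has \emph{pure} dimension two. Otherwise the pullback $M$ of a general point of a one-dimensional component and the pullback $L$ of an ample divisor would contradict Lemma~\ref{lem:index}. So $f_s$ is an isomorphism over a dense open subset of $Z_s$, though it may contract components of $X_s$.

Negative contractions arise as follows. Let $H$ be a relatively ample $\QQ$-divisor, and suppose $K_{X_s}$ is not nef. The largest $u$ for which $H+uK$ is nef on $X_s$ is rational. Large divisible multiples of $H+uK$ are free on $X_s$ and have no higher cohomology. By base change and vanishing, they define a negative contraction $f_H$ over a neighborhood of $s$, which is not an isomorphism on $X_s$. The same construction works relative to any morphism from $X$ to a projective $S$-scheme. Conversely, a negative contraction $f$ that is not an isomorphism on $X_s$ equals $f_H$ for $H = f^*A-K$, with $A$ sufficiently ample.

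\begin{lem} \label{lem:unobstructed}
Let $f : X \to Z$ be a weakly negative contraction of a prestable surface. Replace $Z$ by an affine scheme \'etale over it, and $X$ by its preimage. Then $\Ext^2(L_{\sX},\O_{\sX})=0$, and $\T^1$ is generated by the classes of first order deformations of $\sX$.
\end{lem}

\begin{proof}
By the local-to-global spectral sequence, it is enough to show that $H^2(\T^0)=H^1(\T^1)=0$ and that $\T^1$ is globally generated.

Let $\mathcal{E}$ be the reflexive hull of $T_{X^\nu}(-\log \ov{D})(-\ov{D})$. Then $\nu_* \mathcal{E}$ is a subsheaf of $\T^0$ with quotient supported on $D$, so it suffices to show $R^2(f\nu)_*\mathcal{E}=0$. Only a component $Y$ of $X^\nu$ that maps to a point can contribute. For such a component, $H^2(Y,\mathcal{E})$ is dual to
$$ \Hom \bigl( \O_Y(-K_Y-\ov{D}), \Omega_Y^{[1]}(\log \ov{D}) \bigr). $$
This is zero because $-K_Y-\ov{D}$ is big, whereas on an lc pair a $\QQ$-Cartier rank one subsheaf of $\Omega^{[1]}(\log \ov{D})$ has Iitaka dimension at most one \cite[7.2]{GKKP}.

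Let $C$ be a double curve that maps to a point. Suppose its normalization has genus $g$ and has $k$ points over triple points. By adjunction,
$$ 0 > K_X \cdot C = 2g-2+k+\sum (1-1/r), $$
where the sum is over the points of type \eqref{P2}. Hence $g=0$ and $k \leq 1$. So $D$ is obtained from an affine curve by adding copies of $\PP^1$ one at a time, each meeting the preceding curve in at most one reduced point. A line bundle of nonnegative degree on each $\PP^1$ is then globally generated with $H^1=0$. This applies to $\T^1$, since $\tau \geq 0$.
\end{proof}

\noindent {\bf Definition.} Let $f : X \to Z$ be a birational contraction over $S$, and let $z \in Z_s$. A \emph{smoothing of $f$ at $z$} consists of:
\begin{enumerate}
\item a $\QQ$-Gorenstein family $\X \to V$ over a smooth variety, whose general fiber has canonical singularities;
\item a projective morphism $F : \X \to \Z$ to a flat $V$-scheme, with $RF_*\O_{\X}=\O_{\Z}$;
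\item a map $S \to V$, and an identification of $f$ with the base change of $F$.
\end{enumerate}
Here $S$, $Z$ and $\Z$ may be replaced by \'etale neighborhoods of $s$ and $z$. We do so without comment, and we also write $s$ for its image in $V$. Note that $\X$ and $\Z$ are normal and $F$ is birational.

\begin{lem} \label{lem:lifting}
Let $F$ be a smoothing of $f$ at $z$. Every line bundle on $X$ is pulled back from $\X$. If $f$ factors through a contraction $g : X \to Y$, then $F$ factors through a morphism $\X \to \Y$ that is a smoothing of $g$ at every point over $z$.
\end{lem}

\begin{proof}
Take $\Z$ affine, so that $H^1(\O_{X_s})=H^2(\O_{X_s})=0$. Let $M$ be a line bundle on $X$. Its restriction to $X_s$ lifts to all infinitesimal neighborhoods of $X_s$ in $\X$. By Grothendieck's existence theorem it lifts over $\widehat{\O}_{\Z,z}$. Artin approximation \cite{Ar}, applied to a lift together with its identification on $X_s$, gives a lift $\mathcal{M}$ over an \'etale neighborhood of $z$. Since $H^1(\O_{X_s})=0$, the isomorphism between $M$ and the pullback of $\mathcal{M}$ extends from $X_s$ to $X$ near $f^{-1}(z)$.

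Now let $M$ be the pullback of a sufficiently ample bundle on $Y$. Its powers have no higher cohomology on $X_s$. By base change, $\mathcal{M}$ is generated over $\Z$, and $\Y = \Proj \bigoplus_k F_*\mathcal{M}^k$ has the required properties.
\end{proof}

\begin{prop} \label{prop:smoothings}
Let $f : X \to Z$ be a birational contraction that is weakly negative at $s$, and let $z \in Z_s$.
\begin{enumerate}
\item \label{exists} There is a smoothing of $f$ at $z$ with smooth general fiber, whose Kodaira--Spencer classes generate $\T^1$ along $f^{-1}(z)$.
\item \label{dominated} Any two smoothings of $f$ at $z$ are base changes of a third, compatibly with their identifications over $S$.
\end{enumerate}
\end{prop}

\begin{proof}
We begin with an extension statement. Let $S' \subseteq V$ be a closed subscheme of a smooth affine variety, with ideal $I$ and a point $s$. Let $X' \to S'$ be a $\QQ$-Gorenstein family that is projective over $Z' = \Spec H^0(\O_{X'})$. Suppose the fiber of $X' \to Z'$ at $s$ is an \'etale localization of $f_s$ at $z$. \emph{We claim that, \'etale locally at $z$, these data extend over $V$.}

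Let $A$ be ample on $X'$, and put $\mathcal{L} = \omega \otimes A^N$ on the stack $\sX'$. For $N \gg 0$, the stack $\sX'$ is the stacky Proj of $B = \bigoplus_{m \geq 0} H^0(\sX',\mathcal{L}^m)$ \cite{AH}. Moreover $H^i(\sX'_s,\mathcal{L}^m)=0$ for $i>0$ and $m \geq 0$, so we may assume $B$ is flat over $S'$.

Let $S_n \subseteq V$ be defined by $I \cap \m_s^n$. The ideal of $S_n$ in $S_{n+1}$ is killed by $\m_s$. The obstructions to extending the stack and the line bundle from $S_n$ to $S_{n+1}$ therefore lie in sums of copies of $\Ext^2(L_{\sX'_s},\O)$ and $H^2(\O_{X'_s})$. These groups are zero. Taking section rings, we get compatible flat graded lifts $B_n$ of $B$ over all the $S_n$.

Embed $Z'$ in $S' \times \AA^M$, and present $B$ as the quotient of $\O(S' \times \AA^M)[y]$, with variables $y$ of positive degree, by a row $\phi$ of homogeneous equations. Let $\rho$ be a homogeneous matrix whose columns generate the relations among them. By flatness, $\phi$ and $\rho$ lift compatibly to the $S_n$. In the limit we get homogeneous solutions of
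$$ \tilde{\phi} \tilde{\rho}=0, \qquad \tilde{\phi} \equiv \phi, \qquad \tilde{\rho} \equiv \rho \pmod I $$
with coefficients in the complete local ring of $V \times \AA^M$ at $z$. On choosing generators of $I$, this becomes a finite system of polynomial equations. By \cite{Ar} it has a solution on an \'etale neighborhood $U$ of $z$.

The ring $\tilde{B} = \O_U[y]/(\tilde{\phi})$ restricts to $B$. It is flat over $V$ along the fiber at $s$, because the relations lift. Its non-flat locus is closed and $\mathbb{G}_m$-invariant, so it has closed image in $U$, and we remove that image. The stacky Proj of $\tilde{B}$ is now a flat deformation of $\sX'_s$. After shrinking $U$ its coarse space $\X$ is a $\QQ$-Gorenstein family, since the slc condition is open. Put $\Z = \Spec H^0(\O_{\X})$. By base change, $\Z$ is flat over $V$ and $\O_{\X}$ has no higher direct images on $\Z$. This proves the claim.

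For \eqref{exists}, use Lemma~\ref{lem:unobstructed} to choose finitely many first order deformations whose classes generate $\T^1$. They define a deformation over $\Spec (\CC \oplus \CC^k)$. Glue this to $X \to S$ along the fiber at $s$, embed the new base in a smooth $V$, and apply the claim. At a singular point of $\sX_s$ the resulting family of stacks has an invariant equation $G(x,y,w,v)=0$ in which some $\partial G / \partial v_i$ is a unit. So the total stack is smooth near the fiber over $z$, and its general fiber is smooth. The points with nontrivial stabilizer satisfy $x=y=w=G(0,v)=0$, so they miss the general fiber.

For \eqref{dominated}, let the two smoothings have bases $V_1,V_2$. After multiplying these by affine spaces, we may assume the maps $S \to V_i$ are closed embeddings of affine schemes. We may also assume that both smoothings restrict to the same affine \'etale neighborhood of $z$. By Lemma~\ref{lem:lifting}, an ample bundle on $X$ extends to both $\X_i$. The pushout $\X_1 \sqcup_X \X_2$ is then a $\QQ$-Gorenstein family over $V_1 \sqcup_S V_2$, projective over $\Z_1 \sqcup_Z \Z_2$, because flat modules glue along such pushouts \cite{Fe}. The proof of \eqref{exists} used prestability only for the fiber at $s$. Applied to the pushout, it gives the third smoothing.
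\end{proof}

\subsection{Flips} \label{section:flips}

Let $f : X \to Z$ be a negative birational contraction and $F : \X \to \Z$ a smoothing at $z$. We may assume $-K_{\X}$ is $F$-ample. Since $\X$ is canonical, it has a relative canonical model \cite{BCHM}
$$ F^+ : \X^+ = \Proj \bigoplus_{m \geq 0} F_*\omega^{[m]}_{\X/V} \to \Z. $$
Let $E \subseteq \Z$ be the closed set over which $F$ is not an isomorphism. We use the same letter for its preimage in $Z$, which is the set over which $f$ is not an isomorphism. The map $F^+$ is an isomorphism away from $E$.

Let $\W$ be the normalized graph of $\X \dashrightarrow \X^+$, with projections $p,q$, and write
\begin{equation} \label{discrepancy} p^*K_{\X} = q^*K_{\X^+}+\Gamma. \end{equation}
The divisor $\Gamma$ is exceptional over $\Z$, and $-\Gamma$ is ample over $\Z$. By the negativity lemma \cite[3.39]{KM}, $\Gamma$ is effective and its support is the whole preimage of $E$.

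\begin{lem} \label{lem:localflip}
In this situation:
\begin{enumerate}
\item \label{qgor} $\X^+ \to V$ is a $\QQ$-Gorenstein family with canonical general fiber. No lc center of $(\X^+,\Delta_v)$, and no component or slc center of $\X^+_v$, lies over $E$.
\item \label{bc} For $m \geq 0$ we have $F_*\omega^{[m]}_{\X/V} = RF^+_*\omega^{[m]}_{\X^+/V}$. For any $V' \to V$, the pullback of this sheaf is the direct image of $\omega^{[m]}$ from $\X^+_{V'}$, and it injects into the direct image of $\omega^{[m]}$ from $\X_{V'}$.
\item \label{pullback} If $V'$ is smooth and $\X_{V'} \to V'$ has canonical general fiber, then $\X^+_{V'}$ is the canonical model of $\X_{V'}$ over $\Z_{V'}$.
\end{enumerate}
\end{lem}

\begin{proof}
\eqref{qgor} By \eqref{discrepancy}, the discrepancies of $\X$ and of $(\X,\Delta_v)$ do not decrease on passing to $\X^+$, and they increase for divisors centered over $E$. Apply Lemma~\ref{lem:total}.

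\eqref{bc} The higher direct images vanish for $m \geq 1$ by the Kawamata--Viehweg theorem. For $m=0$ they vanish because $\X$ and $\X^+$ have rational singularities and $RF_*\O_{\X} = \O_{\Z}$. Base change gives the description of the pullback. By \eqref{qgor}, the complement of $E$ has dense preimage in every fiber of $\X^+$. A section of $\omega^{[m]}$ on $\X^+_{V'}$ is determined by its restriction to this open set, where $\X$ and $\X^+$ agree. This gives injectivity.

\eqref{pullback} Let $v$ be the image of a general point of $V'$. The surface $\X_v$ is canonical, so $\X^+_v$ is normal by \eqref{qgor}. By \eqref{bc}, pluricanonical forms on $\X^+_v$, taken over an affine subset of $\Z_v$, are regular on $\X_v$, and hence on any resolution. These forms generate $\omega^{[m]}_{\X^+_v}$ for divisible $m$, so $\X^+_v$ is canonical. By Lemma~\ref{lem:total}, $\X^+_{V'}$ is canonical. It is birational to $\X_{V'}$ and its canonical class is relatively ample, so it is the canonical model.
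\end{proof}

\begin{prop} \label{prop:flip}
Let $f : X \to Z$ be a negative birational contraction of a prestable family. There is a unique graded subalgebra $\R(f) \subseteq \bigoplus_m f_*\omega^{[m]}_{X/S}$ that, for every smoothing $F$, is locally the image of $\bigoplus_m F_*\omega^{[m]}_{\X/V} \otimes_{\O_V} \O_S$. Put $X^+ = \Proj_Z \R(f)$. Then $X^+ \to S$ is a prestable family, $f^+ : X^+ \to Z$ is a contraction, and $\R(f)_m = f^+_*\omega^{[m]}_{X^+/S}$. The construction commutes with base change. The components and double curves of $X^+_s$ are the transforms of those of $X_s$ that do not lie over $E$.
\end{prop}

We call $X^+$ the \emph{flip} of $f$.

\begin{proof}
By Proposition~\ref{prop:smoothings} and Lemma~\ref{lem:localflip}\eqref{pullback}, smoothings exist at every point of $Z$, and any two give the same image. A smoothing at $z$ is also a smoothing at nearby points. So the images glue by \'etale descent. A smoothing of $f$ is a smoothing of any base change of $f$, so the construction commutes with base change. Everything now follows from Lemma~\ref{lem:localflip}, except prestability of the fibers.

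For this we may assume $S$ is a point. Fix $z \in E$, and restrict the smoothing of Proposition~\ref{prop:smoothings}\eqref{exists} to a general curve through $s$. We get a one-parameter smoothing with smooth general fiber. Its class $\theta \in H^0(\T^1)$ has only finitely many zeros on $f^{-1}(z)$, all at ordinary double points lying on contracted double curves. Call such a smoothing \emph{general}. On its general fiber, $F$ contracts disjoint $(-1)$-curves, because $-K$ is $F$-ample. So the general fiber of $\X^+$ is the smooth surface $\Z_t$.

Let $x \in X^+$ lie over $z$. It is not an slc center, and it has a $\QQ$-Gorenstein smoothing. If $X^+$ is normal at $x$, then $x$ is a quotient singularity, hence of type \eqref{P1} \cite[3.10]{KSB}.

Otherwise $x$ lies on the transform $C^+$ of a double curve $C$ of $X$, and the index one cover at $x$ is an ordinary double point or a pinch point \cite[4.21, 4.23]{KSB}. The two branches of $X$ along $C$ are not exchanged by the local monodromy around any point of the normalization of $C$. The same then holds for $C^+$. So the cover is $(xy=0)$, and its group $\mu_r$ preserves each branch. The action is free away from the origin, so we may take the weights to be $(1,b,a)$ with $a,b$ prime to $r$. If $1+b \not\equiv 0 \pmod r$, then every equivariant deformation of the equation $xy$ vanishes at the origin. The general fiber would then have a point of index $r>1$. Hence $x$ is of type \eqref{P2}.

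Finally, the class $\theta^+$ of $\X^+$ is a regular section of $\T^1_{X^+}$ that agrees with $\theta$ away from $E$. At each point of $C$ over $z$, the section $\theta$ generates $\T^1_X$. Choosing a general smoothing at each of the finitely many points $z$ of $f(C) \cap E$, we find
\begin{equation} \label{tauchange} \tau(C^+) = \tau(C) + \sum \operatorname{ord} \theta^+ \geq 0, \end{equation}
where the sum is over the points of $C^+$ lying over $E$.
\end{proof}

The next proof follows the pattern of Shokurov's special termination.

\begin{prop} \label{prop:termination}
There is no infinite sequence of flips of prestable surfaces in which none of the contractions is an isomorphism.
\end{prop}

\begin{proof}
Take a general smoothing, restrict \eqref{discrepancy} to the transforms of the surviving components and double curves, and use adjunction. This gives two facts.
\begin{enumerate}[label=(\alph*)]
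\item For a divisor $P$ over a surviving component, the discrepancy $a(P,X^\nu,\ov{D})$ does not decrease under the flip. It increases if the center of $P$ lies over $E$.
\item On the normalization of a surviving double curve, the coefficients of the different do not increase. They decrease at the points over $E$.
\end{enumerate}
The coefficients in (b) are $1$ at points of type \eqref{P3} and $1-1/r$ at points of type \eqref{P2}. Only finitely many are nonzero, and they lie in a set satisfying the descending chain condition.

Suppose there is an infinite sequence. After discarding finitely many terms, all components and double curves survive, so each $E$ is finite. By (b), after discarding finitely many more, no double curve passes over $E$.

Let $d(X)$ be the number of exceptional divisors with negative discrepancy and center in $X \setminus D$. It is finite because $X \setminus D$ is klt, and by (a) it does not increase. If $f^+$ contracts a curve $P$, then $P$ has discrepancy zero on $X^+$ and hence negative discrepancy on $X$. In that case $d$ drops. So eventually every $f^+$ is an isomorphism. From then on each step contracts a curve and lowers the Picard number of $X^\nu$, which is impossible.
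\end{proof}

By (a), $f^+$ is an isomorphism when $X$ is a smooth surface. In that case a flip is the usual contraction of disjoint $(-1)$-curves.

\subsection{Proof of Theorem~\ref{thm:mmp}} \label{section:uniqueness}

Fix $s \in S$. In this section we shrink $S$ around $s$ freely.

\medskip
\noindent {\bf Definitions.} A \emph{run} from $X$ is a finite sequence of flips of contractions that are not isomorphisms on the fiber at $s$. It is \emph{complete} iff its last term $X_n$ either has $K$ nef on that fiber or has a negative contraction of fiber type. The \emph{outcome} of a complete run is the germ at $s$ of the subalgebra $\bigoplus \pi_*\omega^{[m]}_{X_n/S}$ of $\bigoplus \pi_*\omega^{[m]}_{X/S}$.

A \emph{crepant modification} is a contraction $g : X' \to X$ between prestable families that contracts no component or double curve of $X'_s$, and such that $\omega^{[r]}_{X'/S} = g^*\omega^{[r]}_{X/S}$ for divisible $r$ and $g_*\omega^{[m]}_{X'/S} = \omega^{[m]}_{X/S}$ for all $m \geq 0$.
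\medskip

Complete runs exist by Proposition~\ref{prop:termination}. Likewise, given a birational contraction $X \to Z$, any run over $Z$ can be continued until $K$ is nef over $Z_s$.

Suppose $X$ has a negative contraction of fiber type. Then every component of $X_s$ is covered by $K$-negative curves, so $\pi_*\omega^{[m]}_{X/S}=0$ for $m>0$. Every outcome is then trivial, that is, equal to $\O_S$.

\begin{lem} \label{lem:comparison}
Let $f : X \to Z$ be a negative birational contraction with flip $X^+$, and let $g : X' \to X$ be a crepant modification. Let $X' \dashrightarrow X''$ be a run over $Z$ such that $K_{X''_s}$ is nef over $Z_s$. Then there is a crepant modification $X'' \to X^+$, compatible with the inclusions of pluricanonical algebras in that of $X$.
\end{lem}

\begin{proof}
The contraction $fg$ is weakly negative at $s$. Choose a smoothing $\X' \to \Z$ of it at a point $z \in Z_s$. In the proof of Lemma~\ref{lem:lifting} for $g$ we may take $\mathcal{M} = \omega^{[-r]}_{\X'/V}$. This lifts $g$ to a crepant birational morphism $\X' \to \X$. By Lemma~\ref{lem:total}, $\X \to \Z$ is a smoothing of $f$.

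Lemma~\ref{lem:lifting} also lifts the first contraction of the run. By Proposition~\ref{prop:flip} and Lemma~\ref{lem:localflip}, the relative canonical model of this lift restricts to the first flip, and is a smoothing of it over $Z$. Continuing in this way, we lift the whole run to birational maps $\X' \dashrightarrow \X''$ over $\Z$. All these varieties are canonical, so they have the same pluricanonical algebra over $\Z$. The inclusions of algebras over $S$ are compatible with restriction from this common algebra, by their definition.

Now $K_{\X''}$ is nef on the fiber over $z$. It is therefore nef over a neighborhood of $z$. Indeed, a minimal model program with scaling over $\Z$ for a small $\QQ$-factorialization of $\X''$ terminates \cite{BCHM}, and each of its steps is an isomorphism over a neighborhood of $z$. The base point free theorem gives a crepant morphism $G : \X'' \to \X^+$. By Kawamata--Viehweg vanishing, $RG_*\omega^{[m]}_{\X''/V} = \omega^{[m]}_{\X^+/V}$ for all $m$, and this equality survives base change to $S$. So the pluricanonical algebra of $X''$ over $Z$ equals $\R(f)$ near $z$. The local morphisms $X'' \to X^+$ are the ones defined by this algebra, so they glue.

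It remains to show that no component or double curve $W$ of $X''_s$ is contracted. Choose $z$ in the image of $W$. Since $G$ is crepant, no lc center of $(\X'',\Delta_s)$ lies over $E$. By Lemma~\ref{lem:total}, neither does $W$. Now $W$ is the transform of a component or double curve of $X'_s$, which $g$ does not contract, and $f$ is an isomorphism away from $E$. So $W \to Z$ is generically finite.
\end{proof}

\noindent \emph{Proof of Theorem~\ref{thm:mmp}.} There are four steps.

\medskip
\noindent {\bf Step 1.} \emph{If $X' \to X$ is a crepant modification, then for each complete run from $X$ there is a complete run from $X'$ with the same outcome.}

We use induction on the length of the run. If the length is zero, then either $K$ is nef on both fibers and the algebras agree, or all outcomes are trivial. Otherwise let $f : X \to Z$ be the first contraction. Lemma~\ref{lem:comparison} gives a run from $X'$ to a crepant modification of $X^+$, and the inductive hypothesis applies.

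\medskip
\noindent {\bf Step 2.} \emph{Reduction to the first flip.}

We want to show that all complete runs from $X$ have the same outcome. By Proposition~\ref{prop:termination} and well-founded induction, we may assume this for every nontrivial flip of $X$. We may also assume that $K_{X_s}$ is not nef and that $X$ has no negative contraction of fiber type. The outcome of a complete run then depends only on its first contraction $f$. Call it $R_f$.

Suppose $f' : X \to Z'$ is a negative contraction that factors through $f$. Choose a run over $Z'$ that begins with the flip of $f$ and ends at some $X''$ with $K$ nef over $Z'_s$. By Lemma~\ref{lem:comparison}, applied with $g$ the identity, $X''$ is a crepant modification of the flip of $f'$. By Step 1, $R_f = R_{f'}$.

\medskip
\noindent {\bf Step 3.} \emph{The algebra $R_f$ does not depend on $f$.}

Write two given contractions as $f_{H_0}$ and $f_{H_1}$, and put $H_\lambda = (1-\lambda)H_0+\lambda H_1$ for $\lambda \in [0,1]$. The nef threshold of $H_\lambda$ on $X_s$ is
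$$ u(\lambda) = \min_C \frac{H_\lambda \cdot C}{-K \cdot C}. $$
Here $C$ runs over curves spanning the $K$-negative extremal rays, and by the cone theorem we may assume $0 < -K \cdot C \leq 4$. The function $u$ is bounded. So the curves that attain the minimum for some $\lambda$ have bounded degree, and lie in finitely many numerical classes. Thus $u$ is the minimum of finitely many rational affine functions.

Divide $[0,1]$ at finitely many rational points so that the set of rays attaining the minimum is constant on each open interval. Let $\lambda$ be a rational point of such an interval and $\lambda'$ an endpoint. Every curve of $X_s$ contracted by $f_{H_\lambda}$ is contracted by $f_{H_{\lambda'}}$. By the rigidity lemma, $f_{H_{\lambda'}}$ factors through $f_{H_\lambda}$ near $s$. Step 2 now gives $R_{f_{H_0}} = R_{f_{H_1}}$.

\medskip
\noindent {\bf Step 4.} \emph{A complete run at $s$ is complete at all nearby points}, once the steps that become isomorphisms are dropped.

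This is clear if it ends with a contraction of fiber type. Otherwise consider the set of all points of $S$, closed or not, where $K$ is nef on the geometric fiber of $X_n$. It is stable under generization. By abundance, nefness is equivalent to semiampleness, which spreads out from a point to an open subset of its closure. So the set is open.

The outcomes therefore glue to a subalgebra $R(X/S)$. Since flips commute with base change, $\kappa$ is $-\infty$ near $s$ in the fiber type case. In the nef case, $\kappa$ is the numerical dimension of $K$ on the fiber of $X_n$, by abundance. This is determined by the locally constant numbers $K^2$ and $K \cdot H$. \qed

\subsection{Proof of the Stabilization Theorem} \label{section:stabilization}

The statement is local on $S$, and a complete run pulls back to a complete run. By Theorem~\ref{thm:mmp} we may therefore assume that $K$ is nef with $K^2>0$ on every fiber. The difficulty is that $K$ need not be big on every component, so the usual vanishing theorems do not apply. Step 1 adapts an argument of Ramanujam \cite{R}.

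\medskip
\noindent {\bf Step 1.} \emph{If $X$ is a prestable surface and $L$ is a globally generated line bundle with $L^2>0$, then $H^i(X,\omega_X \otimes L)=0$ for $i>0$.}

A general $C \in |L|$ is a nodal curve. Suppose it is the disjoint union of nonempty curves $C_1,C_2$. These are Cartier divisors with $C_1 \cdot C_2=0$ and $C_i^2 = L \cdot C_i \geq 0$, and one of them has positive square. This contradicts Lemma~\ref{lem:index}. So $C$ is connected.

A connected finite \'etale cover of $X$ is again prestable, so the preimage of $C$ in it is connected by the same argument. Hence $H^1(X,\ZZ/2) \to H^1(C,\ZZ/2)$ is injective. The kernel of $H^1(X,\ZZ) \to H^1(C,\ZZ)$ is a saturated subgroup that vanishes modulo $2$, so it is zero. Both $X$ and $C$ are slc, hence Du Bois, so for each of them $H^1(\O) = \operatorname{Gr}^0_F H^1(\CC)$. By strictness of morphisms of mixed Hodge structures, $H^1(\O_X) \to H^1(\O_C)$ is injective.

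The ideal sequence of $C$ now gives $H^0(L^{-1})=H^1(L^{-1})=0$. Since $X$ is Cohen--Macaulay, Serre duality proves the assertion.

\medskip
\noindent {\bf Step 2.} Let $X$ be a prestable surface with $K_X$ nef and $K_X^2>0$. By abundance there is a morphism $\varphi : X \to Y = \Proj R(X)$ with $\varphi_*\O_X=\O_Y$. \emph{We claim that $R^i\varphi_*\omega_X^{[m]}=0$ for $i>0$ and all $m \in \ZZ$.}

Choose $r$ so that $L=\omega_X^{[r]}$ is the pullback of a very ample bundle on $Y$. Let
$$ \psi : \tilde{X} = \Spec_X \bigoplus_{j=0}^{r-1} \omega_X^{[-j]} \to X $$
be the cyclic cover branched along a general member of $|L|$. It is connected, because it is totally ramified along that curve. It has only Du Val and normal crossing singularities. It is unramified at the triple points and at the generic points of the double curves. So the value of $\tau$ on a double curve of $\tilde{X}$ is a positive multiple of its value on the image curve. Thus $\tilde{X}$ is prestable.

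We have $\psi_*\omega_{\tilde{X}} = \bigoplus_{j=1}^{r} \omega_X^{[j]}$. Step 1, applied to $\psi^*L^k$, gives $H^i(X,\omega_X^{[j]} \otimes L^k)=0$ for $i>0$, $1 \leq j \leq r$ and $k \geq 1$. Taking $k$ large proves the claim for $1 \leq m \leq r$. The projection formula gives it for all $m$.

\medskip
\noindent {\bf Step 3.} \emph{The surface $Y$ is stable, and $\varphi_*\omega_X^{[m]}=\omega_Y^{[m]}$ for all $m$.}

The sheaves $\omega_X^{[m]}$ are Cohen--Macaulay. Grothendieck duality and Step 2 give
$$ R\mathcal{H}om(\varphi_*\omega_X^{[m]},\omega_Y^\bullet) = \varphi_*\omega_X^{[1-m]}[2]. $$
So each $\varphi_*\omega_X^{[m]}$ is Cohen--Macaulay of pure dimension two. In particular $Y$ is a Cohen--Macaulay surface and $\omega_Y = \varphi_*\omega_X$.

Outside a finite subset of $Y$, the fibers of $\varphi$ have dimension at most one, and $\omega_X$ is a line bundle of degree zero on every curve in them. As $R^1\varphi_*\O_X=0$, it is trivial there locally over $Y$ \cite[12.1]{Li}. So $Y$ is Gorenstein in codimension one, and the $S_2$ property gives $\varphi_*\omega_X^{[m]}=\omega_Y^{[m]}$.

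Since $X$ is seminormal and $\varphi_*\O_X=\O_Y$, the surface $Y$ is seminormal. Being Gorenstein in codimension one, it is nodal in codimension one. The sheaf $\omega_Y^{[r]}$ is an ample line bundle whose pullback is $\omega_X^{[r]}$. Hence each component of the normalization of $Y$, with its conductor, is the crepant birational image of a component of $(X^\nu,\ov{D})$. So $Y$ is slc.

\medskip
\noindent {\bf Step 4.} We return to the family $X \to S$. By Step 1 and base change, $K_{X/S}$ is relatively semiample. So $R(X/S)$ is finitely generated, and there is a morphism $\varphi : X \to Y = \Proj R(X/S)$ whose fibers over $S$ are the morphisms of Step 2. By Steps 2 and 3, the sheaves $\varphi_*\omega^{[m]}_{X/S}$ are flat over $S$, commute with base change, and have fibers $\omega^{[m]}_{Y_s}$. For $m=1$ this sheaf is $\omega_{Y/S}$, by duality. The others agree with its powers where the fibers are Gorenstein, so they are the $\omega^{[m]}_{Y/S}$. Thus $Y \to S$ is a stable family.

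The graded pieces of $R(X/S)$ are the direct images of the $\omega^{[m]}_{Y/S}$. For $m \geq 2$ they are locally free and commute with base change, by vanishing. For $m=0,1$ this follows by duality from the same properties of the sheaves $R^i\pi_*\O_Y$, which hold because the fibers are Du Bois \cite[\S 2.5]{K2}. The statement about smooth fibers follows from the last paragraph of \S\ref{section:flips}. If $K_{X/S}$ is ample, there are no flips and $Y=X$. \qed

\section{Examples} \label{section:examples}

\subsection{Log surfaces} \label{section:logsurfaces}

Give $\AA^r$ its toric log structure, and map it to $\AA^1$ by the product of the coordinates.

\medskip
\noindent {\bf Definition.} A morphism $X \to S$ of fs log schemes is a \emph{log surface} iff the following hold. The underlying morphism has connected fibers and is projective \'etale locally on $S$. \'Etale locally on $X$, there are a map of log schemes $S \to \AA^1$ and a strict smooth $S$-morphism $X \to S \times_{\AA^1} \AA^r$ of relative dimension $3-r$, with $1 \leq r \leq 3$.
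\medskip

These are the semistable log surfaces in the sense of Olsson's essentially semistable morphisms \cite{O}. Their fibers are $d$-semistable, meaning that they have normal crossings and $\T^1 \cong \O_D$. Conversely, every connected projective $d$-semistable surface underlies a log surface over the standard log point \cite{KN, O}.

\begin{thm}
The stack of log surfaces is the disjoint union of open and closed substacks indexed by $\kappa \in \{ -\infty,0,1,2 \}$. On the substack $\kappa=2$, the assignment $X \mapsto X^{\rm st}$ is a morphism to the stack of KSBA stable surfaces, extending formation of the canonical model. The part with a fixed value of $\chi = \chi(\O_X)$ maps to the proper stack of stable surfaces with $K^2 \in \{ 1, \dots, 9\chi \}$.
\end{thm}

\begin{proof}
The underlying family of a log surface is prestable, \'etale locally on the base. So the first statement follows from Theorem~\ref{thm:mmp}. For $\kappa=2$, the subalgebra $R(X/S)$ involves no choices and commutes with base change, so it descends along \'etale covers. The Stabilization Theorem then gives the morphism. The bound on $K^2$ and its integrality are proved at the end of \S\ref{section:chern}. Properness for fixed $K^2$ is in \cite{Al, K2}.
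\end{proof}

\subsection{A flip that extracts a curve} \label{section:aflip}

Let $Y \subseteq \PP^3$ be a smooth quintic containing a line $\ell$, so that $\ell^2=-3$. Blow up a point of $\ell$, with exceptional curve $C$. Glue a copy of $\PP^2$ to the resulting surface by identifying a conic with the transform of $\ell$. We get a $d$-semistable surface $X$, since $\tau = -4+4=0$ and the double curve is rational.

The restriction of $K_X$ to the plane is $\O(-1)$. Contracting the plane gives a surface $X_1$ with a point of type $\frac14(1,1)$. In a general smoothing the plane has normal bundle $\O(-2)$, so it contracts to a terminal point. Hence the flip is $X_1$ itself.

Now $K_{X_1} \cdot C = -1/2$. Contracting $C$ gives the surface $Z$ obtained from $Y$ by contracting $\ell$. Its singularity $\frac13(1,1)$ is not a T-singularity, so the flip must extract a curve. By (a) in the proof of Proposition~\ref{prop:termination}, the only candidate is $\ell$. Therefore $X^{\rm st}=Y$.

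The rational map $X \dashrightarrow X^{\rm st}$ is not a morphism, because every map $\PP^2 \to Y$ is constant. Also $R(X)$ is strictly smaller than $\bigoplus H^0(X,\omega_X^m)$. Indeed, in degrees divisible by $3$ the latter contains the canonical ring of $Z$, extended by zero on the plane, and $K_Z$ is nef with $K_Z^2 = K_Y^2+1/3$.

\subsection{Chern numbers} \label{section:chern}

For a prestable surface $X$, put
$$ e(X) = \ctop(X \setminus D) + \sum_x \mu_x + \sum_C \tau(C). $$
Here $x$ runs over the T-singularities, $\mu_x$ is the Milnor number of a $\QQ$-Gorenstein smoothing, and $C$ runs over the double curves. This is an integer, and it equals $c_2$ when $X$ is $d$-semistable.

\begin{lem} \label{lem:noether}
$K_X^2+e(X)=12\chi(\O_X)$.
\end{lem}

\begin{proof}
Let $k$ be the number of triple points, $\tau = \sum \tau(C)$, and $\delta = \sum (1-1/r)$, summed over the points of type \eqref{P2}. Let $\chi_0$ be the holomorphic Euler characteristic of the normalization of $D$. The curve $\ov{D}$ has $3k$ nodes, and its normalization is an \'etale double cover of that of $D$. Hence
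$$ \chi(\O_D) = \chi_0-2k, \qquad \chi(\O_{\ov{D}}) = 2\chi_0-3k, \qquad \ctop(\ov{D}) = 4\chi_0-3k. $$
Also $\ov{D}^2 = \tau+3k$ and $(K_{X^\nu}+\ov{D}) \cdot \ov{D} = -2\chi(\O_{\ov{D}})+2\delta$. It follows that
\begin{align*}
\chi(\O_X) &= \chi(\O_{X^\nu})-\chi_0+k, \\
K_X^2+e(X) &= K_{X^\nu}^2+\ctop(X^\nu)+\sum \mu_x+4\delta-12\chi_0+12k.
\end{align*}

Noether's formula on the minimal resolution expresses $12\chi(\O_{X^\nu})$ as $K_{X^\nu}^2+\ctop(X^\nu)$ plus a local term for each singular point. At a T-singularity this term is $\mu_x$ \cite{HP}. The two points $\frac1r(1,\pm a)$ over a point of type \eqref{P2} together contribute $4(1-1/r)$. To see this, apply the formula to the complete toric surface with rays $(0,\pm 1)$, $(-1,0)$, $(r,a)$. It has exactly these two singular points, with $\ctop=4$ and $K^2=4+4/r$. The lemma follows.
\end{proof}

\begin{lem} \label{lem:euler}
If $X^+$ is the flip of $f : X \to Z$, then $\chi(\O_{X^+})=\chi(\O_X)$ and $e(X^+) \leq e(X)$.
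\end{lem}

\begin{proof}
Both holomorphic Euler characteristics equal $\chi(\O_Z)$.

Consider the fiber of $f$ over a general point of a curve $B \subseteq E$. Each of its components moves in a ruling and has negative degree against $K_X$, so it is a $\PP^1$ meeting $\ov{D}$ at most once. The fiber is connected, and it meets an uncontracted component because $Z$ has pure dimension two. So it is a single $\PP^1$ meeting $D$ once. Thus $X \setminus D$ is an $\AA^1$-bundle over an open subset of $B$, while $X^+$ is smooth and isomorphic to $Z$ there. It follows that, for a suitable finite set $E_0 \subseteq E$, the parts of $X \setminus D$ and $X^+ \setminus D^+$ over $Z \setminus E_0$ have the same Euler characteristic and the same singular points. We enlarge $E_0$ so that it contains the images of the contracted double curves, and every point of $E$ in the image of a surviving one.

For $z \in E_0$ choose a general smoothing, with class $\theta$. The Milnor fiber at a point of type \eqref{P1} has Euler characteristic $1+\mu_x$. At a triple point it has Euler characteristic $0$. At a point of type \eqref{P2} the smoothing is $xy = t\,h(w^r,t)$, with $h(\,\cdot\,,0)$ representing $\theta$, so the Euler characteristic is $\operatorname{ord} \theta$. Integrate these values over $f^{-1}(z)$. The part of the general fiber of $\X$ over a small ball about $z$ then has Euler characteristic
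$$ \ctop \bigl( f^{-1}(z) \setminus D \bigr) + \sum_{f(x)=z} \mu_x + \sum_{f(C)=z} \tau(C). $$
The corresponding number for $\X^+$ is
$$ \ctop \bigl( (f^+)^{-1}(z) \setminus D^+ \bigr) + \sum_{f^+(x)=z} \mu_x + \sum_{x \in D^+, \, f^+(x)=z} \operatorname{ord}_x \theta^+. $$
The first number is at least the second, because the general fiber of $\X$ is a blowup of that of $\X^+$.

Sum these inequalities over $z \in E_0$. By \eqref{tauchange}, the terms $\operatorname{ord} \theta^+$ account exactly for the change in $\tau$ on the surviving double curves. The only double curves not yet counted are those dominating a curve $B \subseteq E$. They contribute $\tau \geq 0$ to $e(X)$ and nothing to $e(X^+)$.
\end{proof}

\noindent \emph{Proof of Theorem~\ref{thm:bmy}.} Since $\kappa(X) \geq 0$, a complete run ends at a surface $X_n$ with $K$ nef, hence semiample. The orbifold Bogomolov--Miyaoka--Yau inequality \cite{La} says that an lc surface pair whose log canonical class has an effective multiple satisfies $(K+\ov{D})^2 \leq 3e_{\rm orb}$. For a reduced boundary, $e_{\rm orb}$ is at most the topological Euler characteristic of its complement. Summing over the components of $X_n^\nu$ gives $K_{X_n}^2 \leq 3e(X_n)$. By Lemmas~\ref{lem:noether} and \ref{lem:euler},
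$$ c_1^2 = K_X^2 \leq K_{X_n}^2 \leq 3e(X_n) \leq 3e(X) = 3c_2. $$
Lemma~\ref{lem:noether} also shows that $K_{X_n}^2$ is an integer and is at most $9\chi(\O_X)$. When $\kappa(X)=2$ it equals $K_{X^{\rm st}}^2$. \qed

\end{document}
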